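\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Sep}{\mathcal{S}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\actdim}{\operatorname{actdim}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cone}{\operatorname{cone}}
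\newcommand{\Conf}{\operatorname{Conf}}

\title{The action dimension of the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The action dimension of a group is the least dimension of a contractible manifold on which it acts properly discontinuously. We prove that the Torelli group of a closed surface of genus $g\ge 2$ has action dimension $4g-6$. The lower bound comes from an obstruction of van Kampen-Flores type. For the upper bound, we prove that the Torelli group has cohomological dimension at most $2g-3$ relative to the complex of separating curves.
\end{abstract}

\maketitle

\section{Introduction}

Recall that the \emph{action dimension} $\actdim(G)$ of a discrete group $G$ is the least dimension of a contractible manifold with a properly discontinuous $G$-action. If $G$ is torsion-free, then this is the least dimension of a manifold which is a $K(G,1)$. The invariant was introduced by Bestvina, Kapovich and Kleiner \cite{BKK}, who bounded it from below by applying the van Kampen obstruction to complexes lying at infinity of $G$. Their method was applied to lattices in semisimple Lie groups by Bestvina and Feighn \cite{BF}, and to right-angled Artin groups by Avramidi, Davis, Okun and Schreve \cite{ADOS}. Despotovic \cite{D} showed that the mapping class group $\Mod(S_g)$ of a closed oriented surface $S_g$ of genus $g\ge 2$ has action dimension $6g-6$, the dimension of Teichm\"uller space.

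The \emph{Torelli group} $\I_g$ is the kernel of the action of $\Mod(S_g)$ on $H_1(S_g;\Z)$. It is torsion-free, and the quotient of Teichm\"uller space by $\I_g$, called \emph{Torelli space}, is a $K(\I_g,1)$. Mess \cite{M} proved that $\I_2$ is a free group of infinite rank, so its action dimension is $2$. Bestvina, Bux and Margalit \cite{BBM} proved that $\I_g$ has cohomological dimension $3g-5$. Since a countable $n$-complex is homotopy equivalent to a $2n$-manifold, their theorem gives
\[
  3g-5\le\actdim(\I_g)\le 6g-10.
\]
As far as we know, the exact value has not been determined for any $g\ge 3$. In this paper, we determine it for all $g$.

\begin{theorem}
\label{main}
For $g\ge 2$, the action dimension of $\I_g$ is $4g-6$. More precisely, Torelli space is homotopy equivalent to a smooth manifold of dimension $4g-6$, and $\I_g$ does not act properly discontinuously on any contractible topological manifold of smaller dimension.
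\end{theorem}

The obstruction that we use lies in the stabilizer of a single curve, and so the proof also gives the following.

\begin{corollary}
\label{subgroup}
Let $G$ be a subgroup of $\I_g$ which contains a finite index subgroup of the stabilizer in $\I_g$ of a nonseparating curve. Then $\actdim(G)=4g-6$.
\end{corollary}

The harder part of Theorem \ref{main} is the upper bound. We will build a manifold from the locus of nodal curves of compact type, by induction on the genus, and then attach handles to it. To bound the indices of the handles, we need the following notion. For a simplicial complex $L$, let $C(L)$ denote its augmented chain complex, graded so that a simplex with $i$ vertices has degree $i$.

\begin{definition}
Let a group $G$ act on a simplicial complex $L$. We write $\cd(G,L)\le n$ if $\Ext^i_{\Z G}(C(L),A)=0$ for all $i>n$ and all $\Z G$-modules $A$.
\end{definition}

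The groups $\Ext^i_{\Z G}(C(L),A)$ are the relative cohomology groups of the map $L\times_GEG\to BG$. Let $\Sep_g$ denote the complex of separating curves of $S_g$.

\begin{example}
If $L$ is empty, then $\cd(G,L)$ is the cohomological dimension $\cd(G)$.
\end{example}

\begin{example}
\label{Mess}
A separating curve of $S_2$ splits $H_1(S_2;\Z)$ into two unimodular sublattices. By \cite{M}, the group $\I_2$ is freely generated by Dehn twists about separating curves, one for each such splitting. Hence $\cd(\I_2,\Sep_2)\le 1$.
\end{example}

Our second theorem extends the last inequality to every genus.

\begin{theorem}
\label{main 2}
For $g\ge 2$, we have $\cd(\I_g,\Sep_g)\le 2g-3$.
\end{theorem}

Thus the homology of $\I_g$ in degrees $2g-2,\ldots,3g-5$ is computed by the stabilizers of separating multicurves.

\begin{corollary}
For every $\Z\I_g$-module $A$, the natural map $H_i^{\I_g}(\Sep_g;A)\to H_i(\I_g;A)$ is bijective for $i\ge 2g-2$ and injective for $i=2g-3$.
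\end{corollary}

For $g=3$, this should be compared with Spiridonov's description of $H_4(\I_3;\Z)$ \cite{S}.

The proof of Theorem \ref{main 2} uses an unoriented variant of the complex of cycles of \cite{BBM}, whose contractibility is shown by means of circle-valued functions as in Hatcher and Margalit \cite{HM}. This reduces the problem to planar surfaces, where we apply Artin's vanishing theorem (Sections \ref{Relative cohomological dimension} and \ref{Proof of Theorem 2}). Section \ref{Manifold models} constructs the manifold. Section \ref{Proof of Theorem 1} proves the lower bound by the method of \cite{BKK}. It uses joins of the kind which appear in \cite{BF}, together with the unit tangent bundle subgroups of Mess \cite{M2}.


\section{Relative cohomological dimension}\label{Relative cohomological dimension}

This section collects formal properties of $\cd(G,L)$, and estimates it for planar surfaces. Note that $\cd(G,L)\le n$ if and only if $C(L)$ is quasi-isomorphic to a complex of projective $\Z G$-modules concentrated in degrees $0,\ldots,n$.

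\begin{lemma}
\label{formal}
\begin{enumerate}
  \item If $H$ is a subgroup of $G$, then $\cd(H,L)\le\cd(G,L)$.
  \item We have $\cd(G_1\times G_2,L_1*L_2)\le\cd(G_1,L_1)+\cd(G_2,L_2)$.
  \item If a normal subgroup $N$ of $G$ acts trivially on $L$, then
  \[
    \cd(G,L)\le\cd(N)+\cd(G/N,L).
  \]
\end{enumerate}
\end{lemma}

\begin{proof}
Projective $\Z G$-modules are projective over $\Z H$, which gives (1). The isomorphism $C(L_1*L_2)\cong C(L_1)\otimes C(L_2)$ gives (2). The spectral sequence
\[
  \Ext^p_{\Z[G/N]}(C(L),H^q(N;A))\Longrightarrow\Ext^{p+q}_{\Z G}(C(L),A)
\]
gives (3).
\end{proof}

By a \emph{curve} of a surface we mean an isotopy class of essential, non-peripheral simple closed curves, and by a \emph{multicurve} a possibly empty set of pairwise disjoint curves. Let $R$ be a closed or punctured surface of negative Euler characteristic, let $G$ be a torsion-free subgroup of its pure mapping class group $\PMod(R)$, and let $L$ be a $G$-invariant full subcomplex of the curve complex of $R$.

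We recall Harvey's bordification \cite{Ha} (see also \cite[Chapter XV]{ACG}). Enlarge the Teichm\"uller space of $R$ by allowing the Fenchel-Nielsen lengths of curves of $L$ to be zero, while keeping their twist coordinates. The result $\widehat{T}$ is a contractible manifold with corners on which $G$ acts freely and properly. Its boundary is the union of faces indexed by the vertices of $L$. A family of faces intersects if and only if it is indexed by a simplex, in which case the intersection is contractible. So by the Mayer-Vietoris double complex of this covering,
\begin{equation}
  \label{bordification}
  \Ext^*_{\Z G}(C(L),A)\cong H^*(\widehat{T}/G,\partial\widehat{T}/G;A).
\end{equation}
In both cases where we use \eqref{bordification}, $\widehat{T}/G$ is the real oriented blow-up of a smooth moduli space of stable curves along its divisor of nodal curves.

We will need Artin's vanishing theorem without any finiteness condition on the stalks (see \cite[Theorem 10.3.8]{KS}).

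\begin{theorem}
\label{Artin}
Let $Y$ be a complex affine variety, and let $\mathcal{F}$ be a sheaf of abelian groups on $Y$ which is locally constant on the strata of an algebraic stratification. Then $H^i(Y;\mathcal{F})=0$ for $i>\dim_\C Y$.
\end{theorem}

Hereafter, let $S=S_g$. The homology class $[c]$ of a curve $c$ of $S$ is defined up to sign. For a multicurve $M$, let $\Lambda(M)$ be the set of nonzero classes, up to sign, of the curves of $M$. Let $L(M)$ be the full subcomplex of the curve complex of $S$ whose vertices are the curves $c\notin M$ which are disjoint from $M$ and satisfy $[c]\in\Lambda(M)\cup\{0\}$. In particular, $L(\emptyset)=\Sep_g$.

We regard each component $R$ of $S-M$ as a punctured surface, and write $L_R$ for the part of $L(M)$ lying in $R$. Then $L(M)$ is the join of the complexes $L_R$. If $R$ is planar, then the class of a curve of $R$ depends only on the partition of the punctures which it induces, and so $\PMod(R)$ acts on $L_R$.

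\begin{proposition}
\label{planar}
Let $M$ be a multicurve without separating curves, and let $R$ be a component of $S-M$ which is a sphere with $n$ punctures. Then
\[
  \cd(\PMod(R),L_R)\le n-3.
\]
\end{proposition}

\begin{proof}
The dual graph of $M$ is connected and has no bridges. Let $\Gamma$ be the graph obtained from it by splitting the vertex $R$ into $n$ leaves, one for each puncture. By a \emph{disjoint pair} we mean two edge-disjoint paths of $\Gamma$, each of which joins two distinct leaves. The four ends of a disjoint pair are distinct. Let $c$ be a curve of $R$, and let $Q\sqcup Q'$ be the induced partition of the leaves, so that $|Q|,|Q'|\ge 2$. We claim the following.
\begin{enumerate}
  \item[(a)] $c\notin L_R$ if and only if there is a disjoint pair both of whose paths join $Q$ to $Q'$.
  \item[(b)] If $c\in L_R$, then there is a disjoint pair such that one path has both ends in $Q$ and the other has both ends in $Q'$.
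\end{enumerate}

A path from $Q$ to $Q'$ gives a loop in $S$ which has intersection number $\pm1$ with $c$, and which meets only those curves of $M$ that are edges of the path. For two edge-disjoint paths, no curve of $M$ meets both loops, and so $[c]\notin\Lambda(M)\cup\{0\}$. If there are no such paths, then by Menger's theorem, $Q$ is separated from $Q'$ by a set $E$ of at most one edge, which we take minimal. Then $c$ and $E$ together bound a subsurface, so $c\in L_R$. This proves (a).

In the latter case, each component of $\Gamma-E$ which is not incident with $E$ is a component of $\Gamma$. It has at least two leaves because the dual graph has no bridges. At most one component meeting $Q$ is incident with $E$. Since $|Q|\ge 2$, some component of $\Gamma-E$ contains two leaves of $Q$. The same holds for $Q'$, and (b) follows.

For a disjoint pair whose paths have ends $p,p'$ and $q,q'$, consider the cross-ratio
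\[
  \chi=\frac{(z_p-z_q)(z_{p'}-z_{q'})}{(z_p-z_{q'})(z_{p'}-z_q)}\colon\overline{\MM}_{0,n}\to\mathbb{P}^1.
\]
It takes the values $0,\infty$ exactly on the boundary divisors whose partitions separate $p$ from $p'$ and $q$ from $q'$. It takes the value $1$ exactly on those whose partitions separate $\{p,p'\}$ from $\{q,q'\}$. Let $\chi_1,\ldots,\chi_m$ be the cross-ratios of all disjoint pairs, and let $W\subset\overline{\MM}_{0,n}$ be the preimage of $(\C^*)^m$ under $(\chi_1,\ldots,\chi_m)$. By (a), $W$ is the complement of the boundary divisors which correspond to curves outside $L_R$. By (b), the regular function $\varphi=\prod_i(\chi_i-1)$ on $W$ vanishes exactly on $W-\MM_{0,n}$.

Since $W\to(\C^*)^m$ is proper, its Stein factorization gives a proper map from $W$ to the affine variety $Y=\operatorname{Spec}\mathcal{O}(W)$. This map is an isomorphism over $\{\varphi\ne0\}$ because $\MM_{0,n}$ is affine. The real oriented blow-up $\widehat{W}$ of $W$ along $W-\MM_{0,n}$ is the space $\widehat{T}/\PMod(R)$ associated with $L_R$. The map $\widehat{W}\to Y$ is proper, and the preimage of the open set $j\colon\MM_{0,n}\hookrightarrow Y$ is the interior of $\widehat{W}$. Hence for every local system $A$,
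\[
  H^*(\widehat{W},\partial\widehat{W};A)\cong H^*(Y;j_!A).
\]
Since $\dim_\C Y=n-3$, the statement follows from \eqref{bordification} and Theorem \ref{Artin}.
\end{proof}


\section{Proof of Theorem \ref{main 2}}\label{Proof of Theorem 2}

This section proves a generalization of Theorem \ref{main 2} to stabilizers of multicurves, which is suitable for induction. For a multicurve $M$, let $\langle M\rangle\subset H_1(S;\R)$ be the span of its classes, and let $\I_M$ be its stabilizer in $\I_g$. We set
\[
  \rank M=\dim\langle M\rangle\quad\text{and}\quad\nu(M)=|\Lambda(M)|-\rank M.
\]
Since $\langle M\rangle$ is isotropic, $\rank M\le g$. We first treat the case of equality.

\begin{lemma}
\label{Lagrangian}
If $M$ has no separating curves and $\rank M=g$, then
\[
  \cd(\I_M,L(M))\le 2g-3-\nu(M).
\]
\end{lemma}

\begin{proof}
The first Betti number of the dual graph of $M$ is $\rank M=g$. So the components $R_1,\ldots,R_p$ of $S-M$ are planar, and $|M|=g+p-1$. If $R_i$ has $n_i$ punctures, then $\sum_i(n_i-2)=2g-2$.

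By Ivanov \cite{I}, an element of $\I_g$ which preserves $M$ preserves each curve of $M$ and each component of $S-M$. It also preserves the orientations of these curves because their classes are nonzero. So there is a homomorphism $\I_M\to\prod_i\PMod(R_i)$, whose kernel consists of the multitwists about $M$ which belong to $\I_g$. By Vautaw \cite{V}, a multitwist belongs to $\I_g$ if and only if for each $a\in\Lambda(M)$, the exponents of the curves of class $a$ sum to zero. Thus the kernel is free abelian of rank $|M|-|\Lambda(M)|$, and it acts trivially on $L(M)$. By Lemma \ref{formal} and Proposition \ref{planar},
\[
  \cd(\I_M,L(M))\le|M|-|\Lambda(M)|+\sum_i(n_i-3)=3g-3-|\Lambda(M)|,
\]
and the right side equals $2g-3-\nu(M)$.
\end{proof}

Next, we provide the contractible complexes which are used to raise the rank.

\begin{lemma}
\label{contractible}
Let $M$ be a multicurve, and let $x\in H_1(S;\Z)$ be a nonzero class which has intersection number zero with every curve of $M$. Then the poset $\PP(M,x)$ of multicurves $M'\supset M$ with $x\in\langle M'\rangle$ is contractible.
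\end{lemma}

\begin{proof}
The class $x$ comes from $H_1(S-M;\Z)$, so it is represented by a closed $1$-manifold disjoint from $M$. Hence the poset is non-empty. Let $K$ be the order complex of a non-empty finite subposet. It suffices to show that the inclusion of $K$ is null-homotopic.

Choose annular neighborhoods of the finitely many curves involved, in such a way that disjoint curves have disjoint annuli. For each of these curves $c$, let $\eta_c$ be a closed $1$-form dual to $c$, which is the pullback of a bump form under the projection of its annulus to an interval. For each vertex $M'$ of $K$, choose a real linear combination $\omega_{M'}$ of the forms $\eta_c$ with $c\in M'$ which is dual to $x$. Assign any one of the forms $\omega_{M'}$ to the apex of the cone $CK$, and extend affinely over simplices. We get closed forms $\omega_z$ for $z\in CK$, all of which are dual to the integral class $x$. Integration from a base point gives a continuous family of smooth maps $f_z\colon S\to\R/\Z$ with $df_z=\omega_z$.

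Every $\omega_z$ vanishes on the boundaries of the annuli of $M$, and so a regular level of $f_z$ misses these circles. Thus each regular level determines a multicurve which is disjoint from $M$ and whose span contains $x$. A regular value of $f_z$ stays regular on a neighborhood of $z$, and the multicurve is constant on a smaller neighborhood. Hence there is a subdivision of $CK$ in which each vertex $v$ has a value $t_v$ that is regular for all $z$ in the closed star of $v$, and that determines one multicurve $M_v$ there.

Two levels of the same map are equal or disjoint. Therefore
\[
  \tau\mapsto M\cup\bigcup_{v\in\tau}M_v
\]
is a poset map from the face poset of the subdivision to $\PP(M,x)$. Suppose that $\tau$ lies in $K$, and let $M_0<\cdots<M_k$ be the smallest simplex of $K$ containing it. For $z\in\tau$, all regular levels of $f_z$ consist of copies of curves of $M_k$, and so the image of $\tau$ is contained in $M_k$. Hence on $K$, the above map is homotopic to $\tau\mapsto M_k$, which is homotopic to the inclusion. Since the above map is defined on $CK$, the inclusion is null-homotopic.
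\end{proof}

\begin{proposition}
\label{stabilizer}
For every multicurve $M$ without separating curves,
\[
  \cd(\I_M,L(M))\le 2g-3-\nu(M).
\]
\end{proposition}

\begin{proof}
We argue by downward induction on $\rank M$, starting from Lemma \ref{Lagrangian}. Suppose $\rank M<g$. Then there is an integral class $x\notin\langle M\rangle$ which has intersection number zero with all curves of $M$. Let $\PP=\PP(M,x)$, which is a contractible $\I_M$-poset by Lemma \ref{contractible}.

For $M'\in\PP$, let $\sigma(M')$ be the set of curves of $M'$ which are vertices of $L(M)$, and let $\QQ$ be the upper ideal of those $M'$ with $\sigma(M')\ne\emptyset$. For a simplex $\tau$ of $L(M)$, the subposet $\{M'\mid\sigma(M')\supset\tau\}$ is $\PP(M\cup\tau,x)$, which is contractible by Lemma \ref{contractible}. So by Quillen's fiber lemma \cite{Q}, the equivariant map $\sigma\colon\QQ\to L(M)$ is a homotopy equivalence. Hence $C(L(M))$ is quasi-isomorphic over $\Z\I_M$ to the relative chain complex $C_*(\PP,\QQ)$. The latter has a basis consisting of the chains $M_0<\cdots<M_k$ with $M_0\notin\QQ$.

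Call the first member $M'$ of such a chain with $\Lambda(M')=\Lambda(M_k)$ its \emph{pivot}. Deleting a member other than the pivot does not change the pivot. Deleting the pivot decreases the pair $(|\Lambda(M')|,-|M'|)$ in the lexicographic order. So these pairs define a finite $\I_M$-invariant filtration of $C_*(\PP,\QQ)$, and the associated graded complex is
\[
  \bigoplus_{M'\in\PP}C^-(M')\otimes C^+(M').
\]
Here $C^-(M')$ and $C^+(M')$ are spanned by the possibly empty parts of the chains below and above the pivot $M'$, and are graded by the number of members.

The multicurves $M''>M'$ with $\Lambda(M'')=\Lambda(M')$ correspond to the simplices of $L(M')$, and so $C^+(M')$ is quasi-isomorphic to $C(L(M'))$. To describe $C^-(M')$, let
\[
  \PP^-=\{M''\in\PP\mid M''<M',\ \Lambda(M'')\ne\Lambda(M')\}.
\]

Suppose $M'\in\QQ$. Then $C^-(M')$ is a shift of $C_*(\PP^-,\PP^-\cap\QQ)$. The assignment $M''\mapsto M''\cup\sigma(M')$ does not change $\Lambda(M'')$. So it is a poset map $\PP^-\to\PP^-\cap\QQ$ which dominates the identity. Hence $C^-(M')$ is acyclic.

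Suppose $M'\notin\QQ$. Then $C^-(M')=C(\PP^-)$. Let $\Delta=\Lambda(M')-\Lambda(M)$, choose a sign for each of its elements, and consider the affine space
\[
  V=\Big\{\lambda\in\R^\Delta\ \Big|\ x-\sum_{a\in\Delta}\lambda_aa\in\langle M\rangle\Big\}.
\]
Its dimension is
\[
  |\Delta|-(\rank M'-\rank M)=\nu(M')-\nu(M).
\]
Let $\mathcal{N}$ be the nerve of the affine subspaces $V\cap\{\lambda_a=0\}$ for $a\in\Delta$. Then $M''\mapsto\Lambda(M')-\Lambda(M'')$ is an order-reversing map from $\PP^-$ to the face poset of $\mathcal{N}$. It is a homotopy equivalence, with inverse sending a face $\tau$ to $\{c\in M'\mid[c]\notin\tau\}$. It is invariant under the stabilizer of $M'$, because $\I_g$ acts trivially on homology. By the nerve theorem, $\mathcal{N}$ is homotopy equivalent to the union of the above subspaces, which is either $V$ or a polyhedron of dimension less than $\dim V$. Hence $C^-(M')$ is quasi-isomorphic to a complex of free abelian groups with trivial action, concentrated in degrees at most $\nu(M')-\nu(M)$.

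Moreover, if $M'\notin\QQ$, then $M'$ has no separating curves, and $\rank M'>\rank M$ because $x\in\langle M'\rangle$. So by the induction hypothesis and Lemma \ref{formal} (1), the $\Ext$ groups of $C^-(M')\otimes C^+(M')$ over the stabilizer of $M'$ in $\I_M$ vanish above degree
\[
  (\nu(M')-\nu(M))+(2g-3-\nu(M'))=2g-3-\nu(M).
\]
By Shapiro's lemma, the same is true of the $\Ext$ groups of the associated graded complex over $\I_M$. Since the filtration is finite, the induction is complete.
\end{proof}

\begin{proof}
[Proof of Theorem \ref{main 2}]
Apply Proposition \ref{stabilizer} to $M=\emptyset$.
\end{proof}


\section{Manifold models}\label{Manifold models}

This section constructs a manifold of dimension $4g-6$ which is homotopy equivalent to Torelli space. Manifolds in this section are smooth and second countable, but need not be compact or connected. We begin with relative forms of two standard arguments (cf. \cite{W1,W2}).

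\begin{lemma}
\label{cells}
Let $(X,Y)$ be a countable CW pair with $X$ connected, and let $k\ge 3$. If $H^i(X,Y;A)=0$ for all $i>k$ and all local systems $A$ on $X$, then $X$ is homotopy equivalent, relative to $Y$, to a complex obtained from $Y$ by attaching countably many cells of dimension at most $k$.
\end{lemma}

\begin{proof}
Let $C_*$ be the relative cellular chain complex of the universal cover of $X$, and let $X'$ be the union of $Y$ and the $(k-1)$-skeleton. The assumption implies that $H_i(C_*)=0$ for $i>k$ and that $C_k/\partial C_{k+1}$ is projective. After adding countably many cancelling pairs of cells of dimensions $k-1$ and $k$, we may assume that this module is free, by the Eilenberg swindle. By the Hurewicz theorem, it is isomorphic to $\pi_k(X,X')$. Attach $k$-cells to $X'$ along a basis. The resulting complex maps to $X$ by a map which is an isomorphism on $\pi_1$ and on the homology of the universal covers, hence a homotopy equivalence.
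\end{proof}

\begin{lemma}
\label{handles}
Let $N$ be a $(2k-1)$-manifold without boundary, and let $X$ be obtained from $N$ by attaching countably many cells of dimension at most $k$. Let $\xi$ be a vector bundle over $X$ with a stable isomorphism $\xi\vert_N\cong TN$. Then there are a $2k$-manifold $P$ with $\partial P=N$ and a homotopy equivalence $f\colon P\to X$ which is the identity on $N$, such that the given stable isomorphism extends to a stable isomorphism $f^*\xi\cong TP$.
\end{lemma}

\begin{proof}
Enumerate the cells so that each is attached to the union of $N$ and earlier cells. We start with $P_0=N\times[0,1]$, and realize the cells one at a time by handles attached to $\partial_+P_i=\partial P_i-N$, where $N=N\times\{0\}$.

Suppose that the next cell has dimension $j\le k$. The manifold $P_i$ is obtained from a collar of $\partial_+P_i$ by attaching handles of index at least $k$. So the attaching map $S^{j-1}\to P_i$ can be deformed into $\partial_+P_i$. Since $2(j-1)<2k-1$, we may take it to be an embedding. Its normal bundle has rank $2k-j\ge j$, and is stably framed by a trivialization of $\xi$ over the cell. Since the rank exceeds the dimension of the sphere, this stable framing comes from an actual framing. We attach a $j$-handle with that framing to get $P_{i+1}$. Then the stable isomorphism extends over $P_{i+1}$. The increasing union $P=\bigcup_i(P_i-\partial_+P_i)$ has the required properties.
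\end{proof}

We now recall the Torelli spaces of curves of compact type (see \cite{H}). By a \emph{summand} we mean a nonzero sublattice $U\subset H_1(S_g;\Z)$ on which the intersection form is unimodular. Let $2h$ be its rank, and let $U_\R=U\otimes\R$.

For $h\ge 2$, let $X(U)$ be the moduli space of stable curves $C$ of compact type and genus $h$ together with a symplectic isomorphism $H_1(C;\Z)\cong U$. These objects have no automorphisms, and so $X(U)$ is a complex manifold of dimension $3h-3$. The nodal curves form a normal crossing divisor $D(U)$, and $X^\circ(U)=X(U)-D(U)$ is the Torelli space of genus $h$. The real oriented blow-up $\widehat{X}(U)$ along $D(U)$ is the space $\widehat{T}/\I_h$ associated with $\Sep_h$. For $h=1$, let $X(U)=X^\circ(U)$ be the space of elliptic curves marked by $U$, which is the upper half plane.

Each node splits $U$ as an orthogonal sum $V\oplus V'$ of summands, and different nodes of one curve give different splittings. So $D(U)$ is a locally finite union of smooth hypersurfaces $D_{V,V'}$. Cutting at the node and stabilizing the two sides, we get a holomorphic map
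\begin{equation}
  \label{cut}
  D_{V,V'}\to X(V)\times X(V').
\end{equation}
We stratify $X(U)$ by the components of the loci with a fixed number of nodes. For a stratum $T$, let $V_1,\ldots,V_r$ be the homology lattices of the irreducible components of positive genus. Then $U=V_1\oplus\cdots\oplus V_r$, and the map
\begin{equation}
  \label{stratum}
  T\to X^\circ(V_1)\times\cdots\times X^\circ(V_r)
\end{equation}
is a smooth fiber bundle, whose fiber parametrizes the positions of the nodes.

\begin{proposition}
\label{model}
For every summand $U$, there are a submanifold without boundary $Z(U)\subset X(U)\times U_\R$ which is a closed subset, and a germ along $Z(U)$ of a smooth map $\Phi_U\colon X(U)\times U_\R\to U_\R^2$, satisfying:
\begin{enumerate}
  \item $Z(U)$ is the zero set of $\Phi_U$, and the restriction of $\Phi_U$ to $T\times U_\R$ is a submersion for every stratum $T$;
  \item over $D_{V,V'}$, the set $Z(U)$ and the germ $\Phi_U$ are the pullbacks of $Z(V)\times Z(V')$ and $\Phi_V\times\Phi_{V'}$ under \eqref{cut} and the identification $U_\R=V_\R\oplus V'_\R$;
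  \item the part $Z^\circ(U)$ of $Z(U)$ over $X^\circ(U)$ projects to $X^\circ(U)$ by a homotopy equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on the rank $2h$ of $U$. For $h=1$, let $Z(U)$ be a point, and let $\Phi_U$ be a chart centered at this point. Suppose $h\ge 2$, and write $X=X(U)$, $X^\circ=X^\circ(U)$, $D=D(U)$ and $\widehat{X}=\widehat{X}(U)$.

We first construct the manifold near $D$. Condition (2) prescribes a set and a germ over each hypersurface $D_{V,V'}$. A curve lying in two of these hypersurfaces is cut by the two nodes into three parts of positive genus, giving $U=V_1\oplus V_2\oplus V_3$. By (2) for smaller summands, both prescriptions restrict over the intersection to the pullbacks of $\prod_iZ(V_i)$ and $\prod_i\Phi_{V_i}$. So they define a closed set $Z_D\subset D\times U_\R$ and a germ along $Z_D$ of a map on $D\times U_\R$.

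Smooth functions on coordinate hyperplanes which agree on the intersections extend smoothly to the ambient space, by inclusion and exclusion. So by a partition of unity, the germ extends to a smooth map $\Phi$ on a neighborhood of $Z_D$ in $X\times U_\R$. Since \eqref{stratum} is a submersion, $\Phi$ is a submersion on each stratum at the points of $Z_D$. After shrinking the neighborhood, $Z_0=\Phi^{-1}(0)$ is a manifold which is transverse to all strata and meets $D\times U_\R$ in $Z_D$. Its dimension is
\[
  (6h-6)+2h-4h=4h-6.
\]

By transversality, $\widehat{Z}_0=Z_0\times_X\widehat{X}$ is a manifold with corners. For a stratum $T\subset D$, the part of $Z_0$ over $T$ is the pullback of $\prod_iZ^\circ(V_i)$ under the fiber bundle \eqref{stratum}. So it maps to $T$ by a homotopy equivalence, by (3) for smaller summands. The open face of $\widehat{X}$ over $T$ is a torus bundle over $T$, and the corresponding open face of $\widehat{Z}_0$ is its pullback. Hence $\widehat{Z}_0\to\widehat{X}$ is a homotopy equivalence over every open boundary face, and so over every intersection of closed boundary faces. By the gluing lemma for homotopy equivalences, the map
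\begin{equation}
  \label{boundary}
  \partial\widehat{Z}_0\to\partial\widehat{X}
\end{equation}
is a homotopy equivalence. Using a collar of $\partial\widehat{Z}_0$, we get a neighborhood $Z_1$ of $Z_D$ in $Z_0$ which is closed in $X\times U_\R$, whose boundary $N$ is a smooth $(4h-7)$-manifold homeomorphic to $\partial\widehat{Z}_0$, and which satisfies $Z_1-Z_D\cong N\times(0,1]$.

Next, we attach handles. We claim that, up to homotopy equivalence, $\widehat{X}$ is obtained from $\partial\widehat{X}$ by attaching countably many cells of dimension at most $2h-3$. For $h\ge 3$, this follows from Theorem \ref{main 2}, \eqref{bordification} and Lemma \ref{cells}. For $h=2$, the boundary has one component for each splitting of $U$, and this component is homotopy equivalent to a circle representing a separating twist. So the claim is the theorem of Mess in Example \ref{Mess}.

By \eqref{boundary}, the claim also holds for the map $N\to X^\circ$. The differential $d\Phi$ frames the normal bundle of $Z_0$, and so gives a stable isomorphism between $TN$ and the pullback of $TX^\circ$. Applying Lemma \ref{handles} with $k=2h-3$, we get a $(4h-6)$-manifold $P$ with $\partial P=N$ and a homotopy equivalence $P\to X^\circ$ extending the projection of $N$. Let $Z(U)=Z_1\cup_NP$. Then $Z(U)-Z_D\to X^\circ$ is a homotopy equivalence, and the stable isomorphism given by $d\Phi$ on $Z_1$ extends to one between $TZ(U)$ and the pullback of $TX$.

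It remains to embed $Z(U)$. We extend the $U_\R$-coordinate from a smaller closed neighborhood of $Z_D$ so as to get a proper map $Z(U)\to X\times U_\R$. Since $8h-6>2(4h-6)$, a small perturbation away from that neighborhood makes it a smooth proper embedding, which still sends $Z(U)-Z_D$ into $X^\circ\times U_\R$. By the above stable isomorphism, the framing $d\Phi$ of its normal bundle near $Z_D$ extends stably over $Z(U)$. Since the normal bundle has rank $4h>\dim Z(U)$, the framing itself extends. A tubular neighborhood then gives a germ $\Phi_U$ which induces this framing and agrees with $\Phi$ near $Z_D$. Conditions (1), (2) and (3) hold by construction.
\end{proof}

\begin{corollary}
\label{upper bound}
For $g\ge 2$, Torelli space is homotopy equivalent to a smooth manifold of dimension $4g-6$.
\end{corollary}

\begin{proof}
Take $Z^\circ(U)$ for $U=H_1(S_g;\Z)$.
\end{proof}


\section{Proof of Theorem \ref{main}}\label{Proof of Theorem 1}

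This section proves the lower bound, and deduces Theorem \ref{main}. Let $K$ be a finite simplicial complex. Its \emph{deleted join} $K^{*2}_\Delta$ is the union of the joins $\sigma*\tau$ over all pairs of disjoint, possibly empty, faces of $K$. The group $\Z/2$ acts freely on it by exchanging the factors. Let
\[
  \cone(K)=K\times[0,\infty)/K\times\{0\},
\]
where the cone over the empty face is the apex. The cone over $K^{*2}_\Delta$ is the union of the sets $\cone(\sigma)\times\cone(\tau)$ over the same pairs of faces. We call its points \emph{opposite pairs}.

Let $J$ be the disjoint union of $\partial\Delta^3$ and a point. Let $K_2$ consist of three points, and let $K_g=K_{g-1}*J$ for $g\ge 3$.

\begin{lemma}
\label{sphere}
The deleted join of $K_g$ is a sphere of dimension $4g-7$.
\end{lemma}

\begin{proof}
In each of $K_2$ and $J$, a set of vertices is a face if and only if its complement is not a face. The deleted join of such a complex on $m$ vertices is a Bier sphere of dimension $m-2$ \cite[Section 5.6]{Ma}. So the deleted joins of $K_2$ and $J$ are $S^1$ and $S^3$. Since deleted joins commute with joins, we get a sphere of dimension $2+4(g-2)-1$.
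\end{proof}

The following is a form of the condition in \cite{BKK} which does not require the group to be finitely generated.

\begin{definition}
\label{at infinity}
Let a group $G$ act freely and cellularly on a contractible CW complex $E$. We say that $K$ \emph{lies at infinity} of $G$ if there are a continuous map $f\colon\cone(K)\to E$, a compact set $C\subset E$ and a function $\bar{f}\colon\cone(K)\to G$ such that:
\begin{enumerate}
  \item $f(x)\in\bar{f}(x)C$ for all $x$;
  \item for every finite set $F\subset G$, the opposite pairs $(x,y)$ with $\bar{f}(x)^{-1}\bar{f}(y)\in F$ form a bounded set.
\end{enumerate}
\end{definition}

By composing $f$ with equivariant maps, we see that this property is independent of $E$ and passes to any group containing $G$. It also passes to finite index subgroups of $G$, by replacing $C$ with a finite union of its translates.

\begin{lemma}
\label{obstruction}
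If $K_g$ lies at infinity of $G$, then $\actdim(G)\ge 4g-6$.
\end{lemma}

\begin{proof}
Let $G$ act properly discontinuously on a contractible $n$-manifold $W$. By passing to the interior, we may assume that $W$ has no boundary. Let $u\colon E\to W$ be a $G$-map. If $uf(x)=uf(y)$, then $\bar{f}(x)^{-1}\bar{f}(y)$ belongs to the finite set of elements $\gamma$ with $u(C)\cap\gamma u(C)\ne\emptyset$. So $uf(x)\ne uf(y)$ for all opposite pairs outside a bounded set. By Lemma \ref{sphere}, we get a $\Z/2$-map
\[
  S^{4g-7}\to\Conf_2(W)=\{(p,q)\in W^2\mid p\ne q\}.
\]

The space $\Conf_2(W)$ fibers over $W$ with fiber $W$ minus a point, and so it has the mod $2$ cohomology of $S^{n-1}$. Let $B$ be its quotient by $\Z/2$, and let $w\in H^1(B;\Z/2)$ be the class of the double cover. By the Gysin sequence, multiplication by $w$ is injective on $H^i(B;\Z/2)$ for $i\ge n$. Since $B$ is a manifold, it follows that $w^n=0$. On the other hand, $w^{4g-7}$ pulls back to a nonzero class on the quotient of $S^{4g-7}$. Thus $n\ge 4g-6$.
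\end{proof}

\begin{proposition}
\label{lower bound}
For $g\ge 2$, the complex $K_g$ lies at infinity of the stabilizer in $\I_g$ of a nonseparating curve.
\end{proposition}

\begin{proof}
These stabilizers are conjugate in $\Mod(S_g)$, so the choice of the curve is immaterial. We argue by induction on $g$. For $g=2$, the twists about two distinct separating curves disjoint from a given nonseparating curve generate a free group of rank two. Three rays in its Cayley tree give the required map.

Suppose $g\ge 3$. Let $b$ be an oriented nonseparating curve of $S_{g-1}$, and let $Q$ be its stabilizer in $\I_{g-1}$. Let $E$ be the Teichm\"uller space of $S_{g-1}$, and let $f\colon\cone(K_{g-1})\to E$ be given by the induction hypothesis for $Q$.

Take an annular neighborhood of $b$, and a small open disk $D$ in it centered on $b$. We obtain $S_g$ by replacing $D$ with a one-holed torus. Let $\alpha$ be the boundary of this torus, and let $c$ be a nonseparating curve in it. The annulus becomes a twice-holed torus $R$, and $R-c$ is a four-holed sphere containing $\alpha$. Choose another curve $\alpha'$ of $R-c$ which induces the same partition of the holes as $\alpha$. Then $\alpha'$ is separating in $S_g$ and crosses $\alpha$. Let $t$ be the Dehn twist about $\alpha'$. It belongs to the stabilizer $G$ of $c$ in $\I_g$.

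Let $\Pi$ be the fundamental group of the unit tangent bundle of $S_{g-1}$. Consider the Birman exact sequence \cite[Section 4.2]{FM}
\[
  1\to\Pi\to\Mod(S_{g-1}-D)\to\Mod(S_{g-1})\to 1,
\]
and let $A$ be the preimage of $Q$. Extending by the identity, we regard $A$ as a subgroup of $G$. Since $A$ fixes $\alpha$ and no nontrivial power of $t$ does, the cosets $At^k$ for $k\in\Z$ are pairwise distinct.

The unit tangent bundles of the hyperbolic surfaces form a fiber bundle over $E$, and $A$ acts freely and properly on its universal cover $E_A$. The unit vectors which are positively tangent to the geodesic $b$ form a circle subbundle. Let $E_B$ be the component of its preimage in $E_A$ determined by the position of $D$, and let $B\subset A$ be the stabilizer of $E_B$. Then $B$ maps onto $Q$, and its kernel acts cocompactly on the fibers of $E_B\to E$. An element of $B$ is represented by a diffeomorphism of $S_{g-1}$ which preserves the oriented curve $b$ and fixes the base vector on it, hence by one which is the identity on the annulus. So $B$ is supported outside $R$, and commutes with $t$.

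Let $V$ be the universal cover of the unit tangent bundle of a fixed hyperbolic surface of genus $g-1$. The pullback under $f$ of the above pair of bundles is trivial, because $\cone(K_{g-1})$ is contractible. Hence there is a $\Pi$-equivariant map
\[
  F\colon\cone(K_{g-1})\times V\to E_A
\]
covering $f$, such that $F(x,o)\in E_B$ for all $x$, where $o\in V$ is a base point. By (1) of Definition \ref{at infinity} for $f$, the image of $F$ is covered by the $A$-translates of a compact set, and the points $F(x,o)$ are covered by the $B$-translates of a compact subset of $E_B$. Let $\bar{F}(x,v)\in A$ be corresponding group elements, chosen so that $\bar{F}(x,o)\in B$.

A trivialization of the unit tangent bundle of the hyperbolic plane $\mathbb{H}^2$ gives $V=\mathbb{H}^2\times\R$. Using geodesic rays in $\mathbb{H}^2$, we identify $V$ with $\cone(\partial\Delta^2*\partial\Delta^1)$, with apex $o$. Since $\partial\Delta^2*\partial\Delta^1$ is a subdivision of $\partial\Delta^3$, this identifies $\cone(J)$ with the union of $V$ and a ray $[0,\infty)$ attached at $o$.

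Note that the opposite pairs in $V$ whose two points are within a given distance, for a $\Pi$-invariant metric, form a bounded set. Indeed, their $\mathbb{H}^2$-coordinates are bounded, because sectors over disjoint closed arcs diverge. Then their $\R$-coordinates differ by a bounded amount and do not have the same sign, so they are bounded too.

Let $E_G$ be a contractible free $G$-complex. Choose an $A$-map $u\colon E_A\to E_G$. Since $B$ commutes with $t$, there is a $B\times\langle t\rangle$-map $u'\colon E_B\times\R\to E_G$ which agrees with $u$ on $E_B\times\{0\}$, where $t$ translates $\R$ by $1$. We define $f'$ and $\bar{f}'$ on $\cone(K_g)=\cone(K_{g-1})\times\cone(J)$ by
\begin{align*}
  f'(x,v)&=u(F(x,v)),&\bar{f}'(x,v)&=\bar{F}(x,v)&&(v\in V),\\
  f'(x,s)&=u'(F(x,o),s),&\bar{f}'(x,s)&=\bar{F}(x,o)t^{\lfloor s\rfloor}&&(s\ge 0).
\end{align*}
Then $f'$ is continuous and satisfies (1) of Definition \ref{at infinity}.

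To verify (2), consider the opposite pairs whose values of $\bar{f}'$ differ by an element of a given finite set. At most one point of such a pair has a positive coordinate $s$. Since the cosets $At^k$ are distinct, $s$ is bounded. So after enlarging the finite set, we may assume that the pair is $((x,v),(y,w))$ with $v,w\in V$. Projecting to $Q$ and using the induction hypothesis, we see that $x$ and $y$ are bounded. Then by the $\Pi$-equivariance of $F$, the distance between $v$ and $w$ is bounded. Since $(v,w)$ is an opposite pair, $v$ and $w$ are bounded as noted above. Thus $K_g$ lies at infinity of $G$.
\end{proof}

\begin{proof}
[Proof of Theorem \ref{main} and Corollary \ref{subgroup}]
By Corollary \ref{upper bound}, $\I_g$ acts freely and properly discontinuously on a contractible smooth manifold of dimension $4g-6$, and so does every subgroup. Conversely, suppose that a subgroup $G\subset\I_g$ contains a finite index subgroup of the stabilizer of a nonseparating curve. Then $K_g$ lies at infinity of $G$ by Proposition \ref{lower bound}, and so $\actdim(G)\ge 4g-6$ by Lemma \ref{obstruction}.
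\end{proof}


\end{document}
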